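\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Coefficient inequalities for functions without zeroes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Taylor coefficients of a zero-free function in the unit ball of $H^\infty$ satisfy $|a_n|<0.8275$ for all $n\ge1$. The previous bound was $0.9991\ldots$, and the Krzy\.z conjecture predicts $2/e$. We also prove the Hummel--Scheinberg--Zalcman conjecture for every $n$ when $p$ is close enough to $1$, depending on $n$.
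\end{abstract}

\maketitle

\section{Introduction}

Every $f(z)=a_0+a_1z+\ldots\in H^p$, $1\le p\le\infty$, satisfies the contractive inequality
\begin{equation}\label{trivial}
|a_n|\le\|f\|_p,
\end{equation}
with equality for $f(z)=z^n$. A smaller constant is expected if $f$ does not vanish in the unit disc $\D$. The conjecture below is due to Krzy\.z \cite{Krz} for $p=\infty$ and to Hummel, Scheinberg and Zalcman \cite{HSZ} for finite $p$. Throughout, $\theta=1-1/p$.

\begin{conjecture}\label{conj}
If $1<p\le\infty$ and $f\in H^p$ has no zeroes in $\D$, then for all $n\ge1$
\begin{equation}\label{hsz}
|a_n|\le(2/e)^{\theta}\,\|f\|_p.
\end{equation}
\end{conjecture}

Equality holds in \eqref{hsz} for
\begin{equation}\label{example}
f_{n,p}(z)=\left(\frac{(1+z^n)^2}{2}\right)^{1/p}\exp\left(\theta\,\frac{z^n-1}{z^n+1}\right).
\end{equation}

For $p=\infty$ the conjecture is known when $n\le5$, the last case being due to Samaris \cite{Sam}. See \cite{MSUV} for the history and \cite{ILV,Mac} for recent work. For finite $p$ it is known when $n=1$ \cite{Bro} and $n=2$ \cite{Suf}. Horowitz \cite{Hor} obtained the first bound below $1$ that is valid for all $n$, namely $0.9998\ldots$. As far as we know, the best such bound has been the following one of Ermers \cite{Erm}.

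\begin{theorem}
If $f$ has no zeroes in $\D$ and $\|f\|_\infty\le1$, then $|a_n|\le\frac45+\frac4\pi\sin\frac{\pi}{20}=0.9991\ldots$ for all $n\ge1$.
\end{theorem}

Our first result removes almost two thirds of the gap between this number and $2/e=0.7357\ldots$.

\begin{theorem}\label{uniform}
Let $\alpha=0.27097\ldots$ be the root of $\cot\alpha+2\alpha=\pi+1$ in $(0,\pi/4)$. If $f$ has no zeroes in $\D$ and $\|f\|_\infty\le1$, then for all $n\ge1$
\begin{equation}
|a_n|\le1-\frac{2\alpha}{\pi}<0.8275.
\end{equation}
\end{theorem}

At the other end of the scale of exponents we reach the conjectured constant, for every coefficient.

\begin{theorem}\label{sharp}
For each $n\ge1$ there is $p_n>1$ such that \eqref{hsz} holds for $1<p<p_n$ and all $f\in H^p$ without zeroes in $\D$. Equality occurs only for $f(z)=cf_{n,p}(\xi z)$ with $c\ne0$ and $|\xi|=1$.
\end{theorem}

These results fall short of the full Conjecture \ref{conj}. The case $p=\infty$ remains open, and we do not know whether $p_n$ can be taken independent of $n$.

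The main new tool for Theorem \ref{uniform} is a sharp distributional inequality. We write $m$ for the normalized Lebesgue measure on the unit circle $\T$.

\begin{theorem}\label{distribution}
Let $w(z)=\sum_{j=1}^Nc_j|z-\zeta_j|^{-2}$, where $c_j>0$ and $\zeta_j\in\T$. If $w\ge\gamma>0$ on $\T$, then for every $s>\gamma$
\begin{equation}\label{arcsin}
m(\{w>s\})\ge\frac2\pi\arcsin\sqrt{\frac\gamma s}.
\end{equation}
\end{theorem}

Equality holds for $w(e^{ix})=\gamma/\cos^2(Nx/2)$. Letting $s\to\infty$ gives $\min_\T w\le\frac14(\sum\sqrt{c_j})^2$, which for equal weights is a result of Ambrus, Ball and Erd\'elyi \cite{ABE}.

Our proof of Theorem \ref{sharp} loosely follows the case split in Kulikov's proof of a contractive Hardy--Littlewood inequality \cite{Kul}. There the deficit in a simple contractive estimate is bounded from below: orthogonality is applied to a power of the zero-free part of the function, and the inner factors are then accounted for one at a time. We first treat the case in which a polynomial attached to the extremal function has no Blaschke factors, and then rule such factors out.

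Several other ingredients have earlier sources. The variational description of extremal functions goes back to \cite{HSZ} and is developed in \cite{MSUV,AM,Mac}. Estimating $a_n$ as an oscillatory integral is the approach of \cite{Hor}. The link with entropy was found, for $p=\infty$, by Agler and McCarthy \cite{AM}, and their entropy conjecture (Lemma \ref{entropy} below) was proved by Lei and Zhang \cite{LZ}. We include proofs of everything we need from these papers.

\section{Extremal functions}\label{sec extremal}

Fix $n\ge1$ and $1<p\le\infty$. Let $M$ be the supremum of $|a_n|$ over the zero-free functions with $\|f\|_p\le1$. By \eqref{trivial} and \eqref{example} we have $(2/e)^\theta\le M\le1$. The supremum is attained, by the theorems of Montel and Hurwitz. We call $f$ \emph{extremal} if it is zero-free, $\|f\|_p=1$ and $a_n=M$.

To an extremal $f$ we attach the real trigonometric polynomial $T$ of degree $n$ with
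\[
\widehat T(-k)=a_{n-k}/M,\qquad 0\le k\le n.
\]
We regard trigonometric polynomials as Laurent polynomials in $z$, and we put
\[
\Pi(z)=z^nT(z),\qquad \sigma T(z)=\sum_{|k|\le n}\Bigl(1-\frac{|k|}n\Bigr)\widehat T(k)z^k.
\]
Thus $\int T\,dm=1$, $\Pi(0)\ne0$, and
\begin{equation}\label{jet}
f(z)=M\Pi(z)+O(z^{n+1}),\qquad z\to0.
\end{equation}
Let $[z^n]h$ denote the $n$th Taylor coefficient of $h$. Expanding the Herglotz kernel, we see that for a real measure $\eta$ and a real number $t$
\begin{equation}\label{pairing}
\Re\,[z^n](\Pi h)=\int T\,d\eta\qquad\text{if}\quad h(z)=it+\int\frac{\zeta+z}{\zeta-z}\,d\eta(\zeta).
\end{equation}

\begin{lemma}\label{structure}
Let $f$ be extremal. Then $T=|Q|^2$ on $\T$ for a polynomial $Q$ of degree $n$ without zeroes in $\D$, and $\Pi=Q^2B$ for a finite Blaschke product $B$. Moreover,
\begin{equation}\label{form}
f=c\,Q^{2/p}e^{-g},\qquad g(z)=\sum_{j=1}^N\lambda_j\frac{\zeta_j+z}{\zeta_j-z},
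\end{equation}
where $|c|=1$, $0\le N\le n$, $\lambda_j>0$, and the $\zeta_j$ are distinct zeroes of $T$ on $\T$. The function $W(z)=-zg'(z)$ satisfies the identity of Laurent polynomials
\begin{equation}\label{critical}
WT=\theta n\,\sigma T+\frac1p\,\frac{zB'}{B}\,T.
\end{equation}
\end{lemma}

\begin{proof}
For finite $p$ let $e^{-g}$ be the singular factor of $f$. For $p=\infty$ write $f=ce^{-g}$ with $|c|=1$ and $g(0)$ real. In both cases $g$ is the Herglotz integral of a positive measure $\mu$.

By \eqref{jet}, for every $h$ analytic in $\D$,
\[
\Re\,[z^n](fe^{-\eps h})=M-\eps M\Re\,[z^n](\Pi h)+O(\eps^2).
\]
The function $fe^{-\eps h}$ is zero-free and has norm at most $1$ when $h=\frac{\zeta+z}{\zeta-z}$ with $\zeta\in\T$ and $\eps>0$. The same is true when $h=g$ and $|\eps|<1$. So \eqref{pairing} gives $T\ge0$ and $\int T\,d\mu=0$. Hence $\mu$ is carried by the zeroes of $T$ on $\T$. These have even order, so there are at most $n$ of them.

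The Fej\'er--Riesz theorem provides $Q$, and we take $B(z)=z^n\overline{Q(1/\bar z)}/Q(z)$. For $p=\infty$ this proves \eqref{form}. For finite $p$ and a polynomial $h$ we have
\[
\Re\,[z^n](fe^{-\eps h})\le M\|fe^{-\eps h}\|_p,
\]
with equality at $\eps=0$. Differentiating gives $\int T\Re h\,dm=\int|f|^p\Re h\,dm$. Thus $|f|^p=T$ on $\T$, the outer factor of $f$ is $Q^{2/p}$, and \eqref{form} follows.

Next we take logarithmic derivatives in \eqref{jet}. Using \eqref{form} and $\Pi=Q^2B$, we get
\[
W=\theta\,\frac{z\Pi'}{\Pi}+\frac1p\,\frac{zB'}B+O(z^{n+1}).
\]
Multiplication by $T=z^{-n}\Pi$ yields
\begin{equation}\label{half}
WT-\frac1p\,\frac{zB'}B\,T=\theta\sum_{k=-n}^0(n+k)\widehat T(k)z^k+O(z).
\end{equation}
The left-hand side is a Laurent polynomial, because the poles of $W$ and $B'/B$ are cancelled by zeroes of $T$. It is real on $\T$, since there $zB'/B=|B'|$ and
\begin{equation}\label{W}
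W(z)=\sum_{j=1}^N\frac{2\lambda_j}{|z-\zeta_j|^2},\qquad z\in\T.
\end{equation}
A real trigonometric polynomial is determined by its coefficients of non-positive index. Therefore \eqref{half} implies \eqref{critical}.
\end{proof}

For a polynomial $Q=q_0+\ldots+q_nz^n$ we write $Q_k=q_0+\ldots+q_kz^k$.

\begin{lemma}\label{fejer}
If $T=|Q|^2$ with $\deg Q\le n$, then $\sigma T\ge T/2$ on $\T$.
\end{lemma}

\begin{proof}
Let $0\le i,j\le n$. There are exactly $n-|i-j|$ integers $k\in[0,n-1]$ for which $i$ and $j$ are both $\le k$ or both $>k$. Hence on $\T$
\[
n\,\sigma T=\sum_{k=0}^{n-1}\bigl(|Q_k|^2+|Q-Q_k|^2\bigr)\ge\frac n2|Q|^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{distribution}}

We begin with an averaging formula of Aleksandrov--Clark type. Let $G$ be a rational function that maps $\D$ into the upper half-plane and is real on $\T$ away from its poles $\xi_k\in\T$. By the Herglotz theorem,
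\[
G(z)=\Re G(0)+i\sum_k\nu_k\frac{\xi_k+z}{\xi_k-z},\qquad\nu_k>0,\qquad\sum_k\nu_k=\Im G(0).
\]
Write $\dot G(e^{ix})=\frac d{dx}G(e^{ix})$. Then $\dot G(z)=\sum_k2\nu_k|\xi_k-z|^{-2}>0$ on $\T$. If no $\zeta_j$ is a pole of $G$, we can interchange the two sums to get
\begin{equation}\label{clark}
\sum_jc_j\dot G(\zeta_j)=2\sum_k\nu_kw(\xi_k).
\end{equation}

Let $K$ be the closure of $\{w>s\}$, where $w(\zeta_j)=+\infty$. The set $\{w=s\}$ is finite, so $m(K)=m(\{w>s\})$. There is nothing to prove if $K=\T$. Otherwise $K$ is a finite union of disjoint closed arcs, $w=s$ at their endpoints, and each $\zeta_j$ is an interior point of $K$.

Put $\beta=\pi m(K)\in(0,\pi)$. As in the work of Stein and Weiss \cite{SW} on the conjugate of a characteristic function, consider
\[
F(z)=\exp\left(\pi i\int_K\frac{\zeta+z}{\zeta-z}\,dm(\zeta)\right).
\]
The arc from $e^{ia}$ to $e^{ib}$ contributes the factor $e^{-i(b-a)/2}(e^{ib}-z)/(e^{ia}-z)$. So $F$ is rational, and its zeroes and poles are the endpoints of the arcs. Its argument is $\pi$ times the harmonic measure of $K$. Thus $F$ maps $\D$ into the upper half-plane, is negative in the interior of $K$, is positive on $\T\setminus K$, and satisfies $F(0)=e^{i\beta}$.

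We apply \eqref{clark} to
\[
G_1=F-\frac1F\qquad\text{and}\qquad G_2=\frac1{1-F}.
\]
The poles of $G_1$ are the endpoints of the arcs, where $w=s$, and $\Im G_1(0)=2\sin\beta$. The poles of $G_2$ lie in $\T\setminus K$, where $w\ge\gamma$, and $\Im G_2(0)=\frac12\cot\frac\beta2$. Consequently
\begin{equation}\label{two}
\sum_jc_j\dot G_1(\zeta_j)=4s\sin\beta,\qquad\sum_jc_j\dot G_2(\zeta_j)\ge\gamma\cot\frac\beta2.
\end{equation}

At a point $\zeta_j$ we have $F=-u$ for some $u>0$, and $\dot F>0$. Since $(1+u^2)(1+u)^2\ge8u^2$,
\[
\dot G_1(\zeta_j)=\Bigl(1+\frac1{u^2}\Bigr)\dot F(\zeta_j)\ge\frac{8}{(1+u)^2}\dot F(\zeta_j)=8\dot G_2(\zeta_j).
\]
Together with \eqref{two} this gives $4s\sin\beta\ge8\gamma\cot\frac\beta2$. Equivalently, $\sin^2\frac\beta2\ge\gamma/s$, which is \eqref{arcsin}.\qed

\section{Proof of Theorem \ref{uniform}}

Let $p=\infty$ and let $f$ be extremal. By Lemma \ref{structure}, $f=ce^{-g}$, and $1\le N\le n$ because $f$ is not constant. Put $w=W/n$. Identity \eqref{critical} now reads $wT=\sigma T$, so Lemma \ref{fejer} gives
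\begin{equation}\label{lower}
w\ge\tfrac12\quad\text{on }\T.
\end{equation}

The points $\zeta_j$ cut the circle into $N$ open arcs, which we identify with intervals of the variable $x$. On each interval $I$ we can write $e^{-inx}f(e^{ix})=e^{i\phi(x)}$ with $\phi$ real. Since $zf'/f=W$, we have $\phi'=n(w-1)$. Moreover,
\begin{equation}\label{cos}
M=\frac1{2\pi}\sum_I\int_I\cos\phi\,dx.
\end{equation}

\begin{lemma}\label{arc}
For every $L>1$ and each of the intervals $I$,
\[
(L-1)\int_I\cos\phi\,dx\le\int_I(L-w)_+\,dx+\frac2n.
\]
\end{lemma}

\begin{proof}
Let $v=\max(w,L)$. Then
\[
\cos\phi=\frac{v-w}{v-1}\cos\phi+\frac{(\sin\phi)'}{n(v-1)}.
\]
The first term is at most $(L-w)_+/(L-1)$.

By \eqref{W}, $w$ is a convex function of $x$ on $I$ and tends to infinity at both ends. So $1/(v-1)$ is unimodal, vanishes at both ends, and does not exceed $1/(L-1)$. Its total variation is therefore at most $2/(L-1)$. Integration by parts bounds the integral of the second term by $2/(n(L-1))$.
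\end{proof}

Summing over the $N\le n$ intervals and using \eqref{cos}, we obtain
\begin{equation}\label{summed}
(L-1)M\le\int(L-w)_+\,dm+\frac1\pi.
\end{equation}

Take $L=1/(2\sin^2\alpha)$, which exceeds $1$ because $\alpha<\pi/4$. By \eqref{W} and \eqref{lower}, Theorem \ref{distribution} applies with $\gamma=\frac12$. Hence
\begin{align*}
\int(L-w)_+\,dm=\int_{1/2}^Lm(\{w\le s\})\,ds
&\le\int_{1/2}^L\Bigl(1-\frac2\pi\arcsin\frac1{\sqrt{2s}}\Bigr)ds\\
&=L\Bigl(1-\frac{2\alpha}\pi\Bigr)-\frac{\cot\alpha}\pi.
\end{align*}
In the last step we used that $s\arcsin(2s)^{-1/2}+\frac12\sqrt{2s-1}$ is a primitive of $\arcsin(2s)^{-1/2}$.

Finally, $\cot\alpha-1=\pi-2\alpha$ by the choice of $\alpha$. So \eqref{summed} becomes
\[
(L-1)M\le(L-1)\Bigl(1-\frac{2\alpha}\pi\Bigr).
\]
Since $1-2\alpha/\pi=0.82749\ldots$, the theorem is proved.\qed

\section{Proof of Theorem \ref{sharp} in the absence of Blaschke factors}

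We need the entropy inequality conjectured in \cite{AM} and proved in \cite{LZ}, together with its case of equality. As in \cite{LZ}, the proof below splits $Q$ by means of its polar derivative and uses Jensen's inequality. It is arranged so that the deficit appears explicitly.

\begin{lemma}\label{entropy}
Let $Q$ be a polynomial of degree $n$ with all its zeroes on $\T$. Suppose that $T=|Q|^2$ has mean $1$. Then
\[
\int T\log T\,dm\ge1-\log2,
\]
and equality is possible only if $T(e^{ix})=1+\cos(nx+x_0)$ for some real $x_0$.
\end{lemma}

\begin{proof}
Let $\xi_1,\ldots,\xi_n$ be the zeroes of $Q$. The function
\[
C(z)=1-\frac{2zQ'(z)}{nQ(z)}=\frac1n\sum_{j=1}^n\frac{\xi_j+z}{\xi_j-z}
\]
has positive real part in $\D$, is purely imaginary a.e.\ on $\T$, and satisfies $C(0)=1$. Put
\[
U=\frac1n\sum_{k=0}^{n-1}Q_k=Q-\frac{zQ'}n=\frac{1+C}2\,Q,\qquad V=\frac1n\sum_{k=0}^{n-1}|Q_k-U|^2.
\]
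On $\T$ we have
\[
\frac1n\sum_{k=0}^{n-1}\overline{Q_k}\,(Q-Q_k)=\overline U(Q-U)-V=\frac T4(1-C)^2-V.
\]
The left-hand side contains only strictly positive frequencies. Therefore
\begin{equation}\label{orth}
\int T(1-C)^2h\,dm=4\int Vh\,dm\qquad\text{for all }h\in H^\infty.
\end{equation}

For $\Re y\ge0$ define
\[
\Phi(y)=\int_0^1\frac{t\,dt}{2-t+ty}.
\]
This function is bounded, has strictly positive real part, and satisfies
\[
(1-y)^2\Phi(y)=y-1-2\log\frac{1+y}2.
\]
Let $X=2/|1+C|^2$. Taking $h=\Phi(C)$ in \eqref{orth} and passing to real parts, we find
\[
\int T\log X\,dm=1-\log2+4\int V\Re\Phi(C)\,dm.
\]

On $\T$ we have $X=\Re\frac2{1+C}$, so $\int X\,dm=1$ by the mean value property. Jensen's inequality for the measure $T\,dm$ then gives $\int T\log(X/T)\,dm\le0$. Hence
\begin{equation}\label{deficit}
\int T\log T\,dm-(1-\log2)\ge4\int V\Re\Phi(C)\,dm\ge0.
\end{equation}

If the left-hand side vanishes, then $V=0$, so $Q_0=\ldots=Q_{n-1}$. This means that $Q=q_0+q_nz^n$, and $|q_0|=|q_n|$ because the zeroes lie on $\T$.
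\end{proof}

\begin{lemma}\label{no blaschke}
Let $1<p<\infty$ and let $f$ be extremal. If the Blaschke product $B$ of Lemma \ref{structure} is constant, then $M=(2/e)^\theta$ and $f(z)=cf_{n,p}(\xi z)$ with $|c|=|\xi|=1$.
\end{lemma}

\begin{proof}
In this case all zeroes of $Q$ lie on $\T$, and $\Pi$ is an outer function with modulus $T$. By \eqref{jet}, for suitable branches of the logarithm, $\log f$ and $\log(M\Pi)$ have the same Taylor coefficients up to order $n$. So they give the same value in \eqref{pairing}. Using \eqref{form}, we get
\[
\frac1p\int T\log T\,dm-\sum_j\lambda_jT(\zeta_j)=\log M+\int T\log T\,dm.
\]
Since $T(\zeta_j)=0$, Lemma \ref{entropy} gives
\[
\log M=-\theta\int T\log T\,dm\le\theta\log(2/e).
\]

The opposite inequality always holds, so we are in the equality case of Lemma \ref{entropy}. After a rotation, $T=1+\cos nx$. Then $\sigma T=1$, and \eqref{critical} gives $W=\theta n/T$. By \eqref{W} this determines the points $\zeta_j$ and the masses $\lambda_j$. So \eqref{form} determines $f$ up to a unimodular factor. The function $f_{n,p}$ is extremal and has the same $T$, which finishes the proof.
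\end{proof}

\section{Proof of Theorem \ref{sharp}}

Fix $n$. By Lemma \ref{no blaschke}, it suffices to show that $B$ is constant for every extremal function once $p$ is close to $1$. Suppose that this fails. Then there are exponents $p_k\to1$, $p_k>1$, and extremal functions $f_k$ whose Blaschke products $B_k$ have zeroes $z_k\in\D$. From now on the index $k$ refers to this sequence.

The polynomials $T_k$ are non-negative and have mean $1$. So their coefficients are bounded by $1$, and $|f_k|^{p_k}=T_k\le2n+1$ on $\T$. Passing to a subsequence, we may assume that $T_k\to T_*$ coefficientwise, $f_k\to f_*$ locally uniformly in $\D$, and $z_k\to\xi\in\overline\D$.

We first identify $T_*$. Since $M_k\to1$, we have $[z^n]f_*=1\ge\|f_*\|_1$. This forces $\bar z^nf_*\ge0$ a.e.\ on $\T$. The real functions $\bar z^nf_*$ and $T_*$ have the same Fourier coefficients of non-positive index, so $f_*=z^nT_*$. By the Hurwitz theorem $f_*$ has no zeroes in $\D$. Hence $T_*$ has degree exactly $n$ and all its zeroes lie on $\T$, so Lemma \ref{entropy} applies to it.

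On the other hand,
\[
(2/e)^{\theta_k}\le M_k\le\|f_k\|_1=\int T_k^{1-\theta_k}\,dm=1-\theta_k\int T_k\log T_k\,dm+O(\theta_k^2),
\]
where the error term is uniform because the $T_k$ are uniformly bounded. Subtracting $1$, dividing by $\theta_k$ and letting $k\to\infty$, we get
\[
\int T_*\log T_*\,dm\le1-\log2.
\]
So the deficit in \eqref{deficit} vanishes, and $T_*=1+\cos(nx+x_0)$. In particular $\sigma T_*=1$.

It remains to examine the Blaschke factor with zero $z_k$. The point $\xi$ is a zero of $z^nT_*$, so it lies on $\T$. Since $T_k$ is real on $\T$, it vanishes at both $z_k$ and $1/\bar z_k$. Write
\[
T_k(z)=(z-z_k)(z^{-1}-\bar z_k)R_k(z).
\]
The Laurent polynomials $R_k$ converge to the Laurent polynomial $R_*$ that equals $T_*(z)/|z-\xi|^2$ on $\T$. Hence
\begin{equation}\label{limits}
R_k(z_k)\to R_*(\xi)=\frac{n^2}2,\qquad\sigma T_k(z_k)\to1.
\end{equation}
In particular, for large $k$ the point $z_k$ is a simple zero of $T_k$ and of $B_k$.

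We now evaluate \eqref{critical} at $z_k$. The left-hand side vanishes, because $W_k$ is analytic in $\D$. The function $B_k'/B_k$ has a simple pole with residue $1$ at $z_k$. Therefore
\[
0=\theta_kn\,\sigma T_k(z_k)+\frac{1-|z_k|^2}{p_k}\,R_k(z_k).
\]
By \eqref{limits}, both terms on the right have positive real part when $k$ is large. This contradiction proves the theorem.\qed

\end{document}
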